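# A short proof of diophantine stability, for all abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mazur and Rubin proved that a simple abelian variety over a number field, with all its endomorphisms defined over that field, is $\ell$-diophantine-stable for a set of primes $\ell$ of positive density. We give a short proof that uses no structure theory of Galois images. It needs neither hypothesis, so it applies to every abelian variety and every curve of positive genus.

## 1. Introduction

Let $K$ be a number field and $\ell$ a prime. A variety $X$ over $K$ is *$\ell$-diophantine-stable* if, for every $n\ge1$ and every finite set $\Sigma$ of places of $K$, there are infinitely many cyclic extensions $L/K$ of degree $\ell^n$, completely split at $\Sigma$, with $X(L)=X(K)$.

**Known results.** Mazur and Rubin [MR, Theorems 1.2 and 1.3], with an appendix by Larsen, proved this for a set of primes $\ell$ of positive density in two cases:

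- $X$ is a simple abelian variety whose $\bar K$-endomorphisms are all defined over $K$;
- $X$ is an irreducible curve of genus at least one, and the $\bar K$-endomorphisms of its Jacobian are all defined over $K$.

They ask whether the hypotheses on simplicity and endomorphisms are needed [MR, Remarks 1.4(1) and 10.4]. I know of no other proof of their theorem.

There are recent related results in rank zero. Fischer and Nordentoft [FN] prove rank stability in abelian extensions for modular abelian varieties over $\mathbb Q$ of analytic rank zero, not necessarily simple. Viray and Vogt [VV] prove that a curve with no rational point and with Jacobian of rank zero has only finitely many cyclic points of each large prime degree.

**What is new.** We give a simpler proof of the Mazur–Rubin theorem, which also removes both hypotheses.

**Theorem 1.** *Let $X$ be an abelian variety over $K$, or an irreducible curve over $K$ whose smooth projective model has genus at least one. Then $X$ is $\ell$-diophantine-stable for all $\ell$ in a set of primes of positive density.*

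The proof in [MR] makes a Selmer group vanish. For this it needs "critical" primes, at which the Frobenius-fixed torsion has length exactly one. Their existence is the subject of Larsen's appendix. It rests on Serre's theory of mod $\ell$ Galois images and Frobenius tori, Pink's theorem on minuscule weights, and representations of algebraic groups in characteristic $\ell$.

We do not make the Selmer group vanish, and we need none of this. We also do without the Larsen–Pink theorem, Serre's homothety theorem, twisted abelian varieties, maximal orders and Poitou–Tate duality. The main addition is one explicit 2-cocycle. We keep Faltings' theorem on $\ell$-torsion, which [MR] also uses. We do not address the count of fields in [MR, §11].

**Outline.** We make two extremal choices: a Selmer group of least dimension, and a symmetric form on it of greatest rank. One lemma of linear algebra, applied twice, shows that the cocycles in the radical of the form take values in an isotropic subspace of $A[\ell]$. On the other hand, new points on a simple factor $B$ of $A$ would give cocycles in the radical whose values span $B[\ell]$, which is not isotropic.

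**Sources of ideas.** From [MR] we take the local conditions, and the use of "silent" primes, whose Frobenius has no fixed vector. The symmetric form is modelled on the Mazur–Tate pairing [MT]. Controlling a second-descent pairing by a Frobenius element in a governing field follows the work of Smith [Sm] and Morgan [Mo] on quadratic twists. Lemma 3 is a version of a lemma of Flanders [Fl]. Lemma 2 is in the spirit of Hasse's work on multiplicative orders [Ha].

## 2. Tools

Write $G_K=\mathrm{Gal}(\bar K/K)$, and $G_v\supset I_v$ for a decomposition group and inertia group at $v$. When we choose a prime by Chebotarev's theorem, we choose $G_v$ so that Frobenius is the prescribed element and not just a conjugate. We regard characters of $G_v$ as characters of $K_v^\times$ by local reciprocity. All cochains are continuous.

We use class field theory and the basic theory of abelian varieties, including the Mordell–Weil theorem. We also use the following standard results.

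**(W)** (Weil.) Suppose $A$ has good reduction at $v$. For $v\nmid\ell$, the characteristic polynomial of Frobenius at $v$ on $T_\ell A$ lies in $\mathbb Z[t]$ and is independent of $\ell$. Its complex roots have absolute value $(\mathrm Nv)^{1/2}$.

**(F)** (Faltings [Fa]; see [Za, §5.4] for this form.) Let $B$ be an abelian variety over $K$. For all large $\ell$, the $G_K$-module $B[\ell]$ is semisimple and $\mathrm{End}_K(B)/\ell\to\mathrm{End}_{G_K}(B[\ell])$ is bijective.

**(K)** Let $E$ be a number field and $m$ a prime power, with $\sqrt{-1}\in E$ if $m$ is even. Then every homomorphism $E^\times\to\mu_m$ has the form $a\mapsto g(a^{1/m})/a^{1/m}$ for some $g\in G_{E(\mu_m)}$. This is Kummer theory together with $H^1(E(\mu_m)/E,\mu_m)=0$ [NSW, §IX.1].

**(B)** There are injections $\mathrm{inv}_v:H^2(K_v,\mu_\ell)\to\mathbb F_\ell$ with the following properties [NSW, §VIII.1], [Se, Ch. XIV]. The invariants of a class in $H^2(K,\mu_\ell)$ sum to zero, and the class is zero if they all vanish. If $(a)$ is the Kummer class of $a\in K_v^\times$ and $\psi\in\mathrm{Hom}(G_v,\mathbb F_\ell)$, then
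$$\mathrm{inv}_v\big((a)\cup\psi\big)=\psi(a).$$

**(T)** (Tate; see [Mi, I, §§3 and 6].) The image of the Kummer map $A(K_v)\to H^1(K_v,A[\ell])$ is isotropic for the cup product given by the Weil pairing of any polarization over $K$.

**Lemma 2.** *Let $A\ne0$ be an abelian variety over $K$. For a set of primes $\ell$ of positive density, some element of $G_K$ acts on $A[\ell]$ as $-1$.*

*Proof.* Let $\phi$ be a Frobenius element at a prime of good reduction, of residue characteristic $p$. Let $\pi_j$ be its eigenvalues, and let $E$ be the number field generated by them and $\sqrt{-1}$. Define
$$w:E^\times\to\mathbb Z,\qquad w(a)=\mathrm{ord}_p\,\mathrm N_{E/\mathbb Q}(a).$$
By (W), $w$ takes the same positive value at every $\pi_j$. Let $m$ be the power of $2$ for which this value is an odd multiple of $m/2$, and let $\zeta$ generate $\mu_m$.

Apply (K) to $a\mapsto\zeta^{w(a)}$. We obtain $g\in G_{E(\mu_m)}$ with $g(\pi_j^{1/m})=-\pi_j^{1/m}$ for all $j$. The field $E(\mu_m,\pi_1^{1/m},\pi_2^{1/m},\dots)$ is Galois over $\mathbb Q$. For a set of primes $\ell\nmid 2p$ of positive density, it has an unramified prime $\lambda\mid\ell$ with Frobenius $g$. Then $\ell\equiv1\pmod m$ and
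$$\pi_j^{(\ell-1)/m}\equiv-1\pmod\lambda\qquad\text{for all }j.$$
So $\phi^{(\ell-1)/m}$ acts on $A[\ell]$ as minus a unipotent map. Its $\ell^k$-th power acts as $-1$ for large $k$. ∎

**Lemma 3.** *Let $x,y:U\to U'$ be linear maps of finite-dimensional $\mathbb F_\ell$-vector spaces. Suppose that $\operatorname{rank}x<\ell$ and that $\operatorname{rank}(y+sx)\le\operatorname{rank}y$ for all $s\in\mathbb F_\ell$. Then $x(\ker y)\subset\operatorname{im}y$.*

*Proof.* Let $e_0\in\ker y$, and let $ye_1,\dots,ye_r$ be a basis of $\operatorname{im}y$. The expression
$$(y+sx)e_0\wedge(y+sx)e_1\wedge\dots\wedge(y+sx)e_r$$
is a polynomial in $s$ of degree at most $\operatorname{rank}x<\ell$. It vanishes on $\mathbb F_\ell$, so its coefficients vanish. The coefficient of $s$ is $xe_0\wedge ye_1\wedge\dots\wedge ye_r$. Hence $xe_0\in\operatorname{im}y$. ∎

## 3. The rank does not grow

**Proposition 4.** *Let $A\neq0$ be a product of $K$-simple abelian varieties. Let $\ell$ be a prime such that:*

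1. *$\ell\ge5$ and $\ell>2\dim A$;*
2. *each factor satisfies the conclusion of (F) and has a polarization over $K$ of degree prime to $\ell$;*
3. *some $\tau\in G_K$ acts on $A[\ell]$ as $-1$.*

*Then for every $n\ge1$ and every finite set $\Sigma$ of places, there are infinitely many cyclic extensions $L/K$ of degree $\ell^n$, completely split at $\Sigma$, such that $\mathrm{Gal}(L/K)$ acts trivially on $A(L)\otimes\mathbb Q$.*

The proof occupies this section.

### Setup

Put $m=\ell^n$ and $V=A[\ell]$. Enlarge $\Sigma$ to contain the infinite places, the places above $\ell$ and the places of bad reduction. The product polarization gives an alternating $G_K$-equivariant pairing $\langle\ ,\ \rangle:V\times V\to\mu_\ell$, which is nondegenerate on the $\ell$-torsion of each factor.

Fix a generator $\zeta$ of $\mu_m$. We write $\mu_\ell$ additively, identifying its underlying group with $\mathbb F_\ell$ by $\zeta^{m/\ell}\mapsto1$. For a character $\chi$ with values in $\mathbb Z/m$, write $\bar\chi$ for its reduction mod $\ell$.

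Every element of a profinite group is the product of an $\ell$-part and a prime-to-$\ell$ part. Replace $\tau$ by its prime-to-$\ell$ part. Then $\tau$ still acts as $-1$ on $V$, and it fixes every cyclic extension of $K$ of degree $m$. It fixes $\mu_\ell$, by the Weil pairing. Hence it also fixes the field
$$F=K\big(\mu_m,(K^\times)^{1/m}\big),$$
which is Galois over $K$ and pro-$\ell$ over $K(\mu_\ell)$. Let $H\subset G_K$ be the subgroup acting trivially on both $F$ and $V$.

Let $Z$ be the space of cocycles $c:G_K\to V$ with $c(\tau)=0$. Since $\tau-1$ is invertible on $V$, the map $Z\to H^1(K,V)$ is bijective. For $g\in G_K$ the commutator $g\tau g^{-1}\tau^{-1}$ lies in $H$, and for $c\in Z$,
$$c(g\tau g^{-1}\tau^{-1})=c(g)-g\,c(g^{-1})=2c(g).$$
So the element $g^*=(g\tau g^{-1}\tau^{-1})^{(\ell+1)/2}$ satisfies
$$g^*\in H,\qquad c(g^*)=c(g)\quad\text{for all }c\in Z.\tag{1}$$

### Step 1. A Selmer group of least dimension

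A *datum* consists of:

- a finite set $T$, possibly empty, of primes outside $\Sigma$ that split completely in $K(V,\mu_m)$;
- for each $\mathfrak p\in T$, a character $\chi_{\mathfrak p}:G_{\mathfrak p}\to\mathbb Z/m$ that is surjective on $I_{\mathfrak p}$.

Its *Selmer group* is the space of $c\in Z$ such that:

- for $v\in\Sigma$, the class of $c|_{G_v}$ lies in the Kummer image of $A(K_v)$;
- for $\mathfrak p\in T$, we have $c|_{G_{\mathfrak p}}=\bar\chi_{\mathfrak p}\cdot e$ for some $e\in V$;
- for all other $v$, $c$ is unramified, that is, $c(I_v)=0$.

This space is finite, since only finitely many classes are unramified outside a given finite set. Each local condition is isotropic for the cup product. The three reasons are, respectively, (T), the identity $\bar\chi_{\mathfrak p}\cup\bar\chi_{\mathfrak p}=0$ in cohomology, and $H^2(\widehat{\mathbb Z},\mu_\ell)=0$.

**Fix a datum whose Selmer group $S$ has the least possible dimension.** We claim that
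$$\langle c(g),c'(g)\rangle=0\qquad\text{for all }c,c'\in S,\ g\in G_K.\tag{2}$$

By (1) we may assume $g\in H$. Take a finite Galois extension of $K$ that contains $K(V,\mu_m)$ and through which all elements of $S$ factor. Choose an unramified prime $\mathfrak p\notin\Sigma\cup T$ with a Frobenius element $\phi$ equal to $g$ on this field. Then $\mathfrak p$ splits completely in $K(V,\mu_m)$. The largest abelian quotient of $G_{\mathfrak p}$ of exponent $m$ is free over $\mathbb Z/m$ on $\phi$ and a generator $\iota$ of tame inertia.

Let $S'\supset S$ be the finite space obtained by dropping the condition at $\mathfrak p$. Define $x,y:S'\to V$ by $x(c)=c(\phi)$ and $y(c)=c(\iota)$. Then $\ker y=S$. For $s\ne0$, the kernel of $y+sx$ is the Selmer group of another datum: add $\mathfrak p$ to $T$, with $\chi_{\mathfrak p}(\iota)=1$ and $\bar\chi_{\mathfrak p}(\phi)=-1/s$.

By minimality, $\operatorname{rank}(y+sx)\le\operatorname{rank}y$ for all $s$. Also $\operatorname{rank}x\le\dim V<\ell$. So Lemma 3 gives $c''\in S'$ with
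$$c''(\iota)=c'(\phi)=c'(g).$$

The class of $c\cup c''$ vanishes at every place other than $\mathfrak p$, by isotropy. By (B) it vanishes at $\mathfrak p$ too. Let $\nu,\rho$ be the basis of $\mathrm{Hom}(G_{\mathfrak p},\mathbb F_\ell)$ dual to $\phi,\iota$. On $G_{\mathfrak p}$ we have
$$c=\nu\cdot c(g),\qquad c''=\nu\cdot c''(\phi)+\rho\cdot c'(g).$$
So the class of $c\cup c''$ at $\mathfrak p$ is $(\nu\cup\rho)\otimes\langle c(g),c'(g)\rangle$. The cup product on $\mathrm{Hom}(G_{\mathfrak p},\mathbb F_\ell)$ is alternating, and it is nondegenerate by the formula in (B). Thus $\nu\cup\rho\ne0$, and (2) follows.

### Step 2. A symmetric form of greatest rank

For $c,c'\in S$, consider the 2-cocycle $(c\cup c')(g,h)=\langle c(g),g\,c'(h)\rangle$. Expanding $\langle c(gh),c'(gh)\rangle=0$ and using (2) gives
$$c\cup c'=c'\cup c\quad\text{as functions on }G_K\times G_K.\tag{3}$$
This cocycle is locally trivial everywhere, so by (B) it is the coboundary of a cochain $u_{c,c'}:G_K\to\mu_\ell$. That is,
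$$u_{c,c'}(gh)=u_{c,c'}(g)+g\,u_{c,c'}(h)-\langle c(g),g\,c'(h)\rangle.\tag{4}$$
By (3), we can choose these cochains symmetrically on pairs of basis vectors of $S$ and extend bilinearly. Then for each $g\in G_K$, the map $u(g):(c,c')\mapsto u_{c,c'}(g)$ is a symmetric bilinear form on $S$.

Let $\mathfrak p\in T$, and write $c=\bar\chi_{\mathfrak p}e$ and $c'=\bar\chi_{\mathfrak p}e'$ on $G_{\mathfrak p}$. By (2),
$$\langle e,e'\rangle=0.\tag{5}$$
So $u_{c,c'}$ restricts to a cocycle on $G_{\mathfrak p}$. For $\sigma\in G_K$ we can therefore define a symmetric bilinear form $\eta_\sigma:S\times S\to\mathbb F_\ell$ by
$$\eta_\sigma(c,c')=u_{c,c'}(\sigma)+\sum_{\mathfrak p\in T}\mathrm{inv}_{\mathfrak p}(u_{c,c'}\cup\bar\chi_{\mathfrak p}).$$

For $a\in K^\times$ put $f(a)=-\sum_{\mathfrak p\in T}\chi_{\mathfrak p}(a)$. Call $\sigma\in G_{K(\mu_m)}$ *admissible* if:

- (a) $\sigma(a^{1/m})=\zeta^{f(a)}a^{1/m}$ for all $a\in K^\times$;
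- (b) $\sigma$ fixes no nonzero vector of $V$;
- (c) $c(\sigma)=0$ for all $c\in S$.

Admissible elements exist. By (K), some $g_0\in G_{K(\mu_m)}$ satisfies (a). Its $\ell$-part $g_1$ also satisfies (a), and is unipotent on $V$. So $g_2=\tau g_1$ satisfies (a) and (b). By (1), the element $(g_2^*)^{-1}g_2$ satisfies all three conditions.

**Fix an admissible $\sigma$ for which $\eta_\sigma$ has the greatest possible rank.** Let $R\subset S$ be the radical of $\eta_\sigma$. We claim that
$$\langle c(g),c'(h)\rangle=0\qquad\text{for all }c,c'\in R,\ g,h\in G_K.\tag{6}$$

By (1) we may assume $g,h\in H$. Define a bilinear form on $S$ by $\beta(c,c')=\langle c(g),c'(h)\rangle$. Its rank is at most $\dim V<\ell$. By (3), $\langle c(h),c'(g)\rangle=-\beta(c,c')$. So (4) gives
$$u(gh)-u(hg)=-2\beta.$$

The commutator $z=(hg)^{-1}gh$ lies in $H$. Every element of $S$ is a homomorphism on $H$, and so vanishes at $z$. Hence (4) gives $u(tz)=u(t)+u(z)$ for every $t\in G_K$ that fixes $\mu_\ell$. Taking $t=hg$ shows that $u(z)=-2\beta$.

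For every $k\ge0$ the element $\sigma z^k$ is therefore admissible, and
$$\eta_{\sigma z^k}=\eta_\sigma-2k\beta.$$
By maximality, $\operatorname{rank}(\eta_\sigma+s\beta)\le\operatorname{rank}\eta_\sigma$ for all $s\in\mathbb F_\ell$. Apply Lemma 3 to $\beta$ and $\eta_\sigma$, viewed as maps from $S$ to its dual. For $c\in R$ it gives $c''\in S$ with $\beta(c,\cdot)=\eta_\sigma(c'',\cdot)$. This functional vanishes on $R$, which proves (6).

### Step 3. The fields $L$

Let $M\supset K(V,\mu_m)$ be a finite Galois extension of $K$ through which all $c\in S$ and all $u_{c,c'}$ factor. Choose a finite set of places $\Sigma'\supset\Sigma$, disjoint from $T$, such that $\Sigma'\cup T$ contains the primes ramified in $M$ and generates the class group of $K$. Let $U$ be the group of $(\Sigma'\cup T)$-units of $K$. The idele class group of $K$ is then $J/U$, where
$$J=\prod_{v\in\Sigma'\cup T}K_v^\times\times\prod_{v\notin\Sigma'\cup T}\mathcal O_v^\times.$$

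Let $\mathfrak q\notin\Sigma'\cup T$ be any of the infinitely many primes whose Frobenius on $M(U^{1/m})$ is $\sigma$. Then $\mu_m\subset K_{\mathfrak q}$. Define a surjection $\chi_{\mathfrak q}:\mathcal O_{\mathfrak q}^\times\to\mathbb Z/m$ by
$$\zeta^{\chi_{\mathfrak q}(a)}=\mathrm{Frob}_{\mathfrak q}(a^{1/m})/a^{1/m}.\tag{7}$$

By (a), the character $(a_v)\mapsto\chi_{\mathfrak q}(a_{\mathfrak q})+\sum_{\mathfrak p\in T}\chi_{\mathfrak p}(a_{\mathfrak p})$ of $J$ vanishes on $U$. By class field theory it defines a surjection $\chi:G_K\to\mathbb Z/m$ with $\chi|_{G_{\mathfrak p}}=\chi_{\mathfrak p}$ for $\mathfrak p\in T$.

Let $L$ be the cyclic extension of degree $m$ cut out by $\chi$. It is completely split at $\Sigma'$, totally ramified at $T\cup\{\mathfrak q\}$, and unramified elsewhere. Different primes $\mathfrak q$ give different fields.

Let $\gamma\in\mathrm{Gal}(L/K)$ be the generator with $\chi(\gamma)=1$, and put $\delta=\gamma-1$. It remains to show that $\gamma$ acts trivially on $A(L)\otimes\mathbb Q$.

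### Step 4. Points give cocycles in the radical

For $Y\in A(L)$, the element $\tau$ acts on the $V$-torsor $[\ell]^{-1}(Y)$ with linear part $-1$. It therefore has a unique fixed point, which we call $Y/\ell$. By uniqueness, $Y\mapsto Y/\ell$ is additive and commutes with $\mathrm{End}_K(A)$. Define a cochain $\kappa_Y:G_K\to V$ by
$$\kappa_Y(g)=g(Y/\ell)-(gY)/\ell.$$
It is additive in $Y$, and $\kappa_Y(\tau)=0$. If $Y\in\ell A(L)$, then $\kappa_Y=0$. Conversely, if $\kappa_Y=0$, then $G_L$ fixes $Y/\ell$, so $Y\in\ell A(L)$. Directly from the definition,
$$\kappa_Y(gh)=g\,\kappa_Y(h)+\kappa_{hY}(g).\tag{8}$$

The value $\kappa_Y(g)$ depends only on $g(Y/\ell)$. For $Y\in\delta A(L)$, the cochain $\kappa_Y$ has the following local properties.

- (i) For $v\in\Sigma$, the restriction $\kappa_Y|_{G_v}$ is a Kummer cocycle of $Y\in A(K_v)$. This holds because $v$ splits completely in $L$.
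- (ii) For $v\notin\Sigma\cup T\cup\{\mathfrak q\}$, it factors through $G_v/I_v$. This holds because $L$ is unramified at $v$, $A$ has good reduction at $v$, and $v\nmid\ell$.
- (iii) For $\mathfrak p\in T$, the restriction $\kappa_Y|_{G_{\mathfrak p}}$ factors through $\chi_{\mathfrak p}$. Indeed, $\gamma$ lies in the inertia group, so $Y$ reduces to zero. The kernel of reduction in $A(L_{\mathfrak p})$ is $\ell$-divisible, and $V\subset A(K_{\mathfrak p})$. Hence $Y/\ell\in A(L_{\mathfrak p})$.

**Claim.** *If $P\in\delta^2A(L)$ and $\delta P\in\ell A(L)$, then $\kappa_P\in R$.*

*Proof.* Write $P=\delta Q$ with $Q\in\delta A(L)$. Put $c=\kappa_P$ and $b=\kappa_Q$. Modulo $\ell A(L)$, we have $hP\equiv P$ and $hQ\equiv Q+\bar\chi(h)P$ for all $h\in G_K$. So (8) shows that $c\in Z$ and that
$$b(gh)=b(g)+g\,b(h)+\bar\chi(h)\,c(g),\qquad\text{that is,}\qquad db=-c\cup\bar\chi.\tag{9}$$

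By (i)–(iii), $c$ satisfies the conditions defining $S$ away from $\mathfrak q$. On $I_{\mathfrak q}$, the cocycle $c$ is a homomorphism that factors through tame inertia. If $\phi$ is a Frobenius element at $\mathfrak q$ and $t\in I_{\mathfrak q}$, then
$$\sigma\,c(t)=c(\phi t\phi^{-1})=\mathrm N\mathfrak q\cdot c(t)=c(t).$$
By (b), $c(t)=0$. Hence $c\in S$.

Now let $c'\in S$. Since $du_{c',c}=c'\cup c$, equation (9) shows that
$$\omega=u_{c',c}\cup\bar\chi-c'\cup b$$
is a 2-cocycle with values in $\mu_\ell$. We compute its invariants.

*At $v\in\Sigma$.* Here $\bar\chi$ vanishes on $G_v$. The invariant is $0$ by (i) and (T).

*At $v\notin\Sigma\cup T\cup\{\mathfrak q\}$.* The restrictions of $c'$, $b$ and $\bar\chi$ factor through $G_v/I_v$. So does that of $u_{c',c}$, unless $v\in\Sigma'$, in which case $\bar\chi$ vanishes on $G_v$. Thus $\omega|_{G_v}$ is inflated from $\widehat{\mathbb Z}$, and the invariant is $0$.

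*At $\mathfrak p\in T$.* Write $c'=\bar\chi_{\mathfrak p}e'$ on $G_{\mathfrak p}$. By (5) and (9), the function $g\mapsto\langle e',b(g)\rangle$ is a homomorphism on $G_{\mathfrak p}$. By (iii) it is a multiple of $\bar\chi_{\mathfrak p}$. So $c'\cup b$ restricts to a multiple of $\bar\chi_{\mathfrak p}\cup\bar\chi_{\mathfrak p}$, whose class is zero. The invariant of $\omega$ is therefore $\mathrm{inv}_{\mathfrak p}(u_{c',c}\cup\bar\chi_{\mathfrak p})$.

*At $\mathfrak q$.* The image of $G_{\mathfrak q}$ in $\mathrm{Gal}(M/K)$ is generated by $\sigma$. By (c), $c'$ vanishes on $G_{\mathfrak q}$. Hence $u_{c',c}$ restricts to an unramified cocycle, whose class is $(a)$ for some $a\in\mathcal O_{\mathfrak q}^\times$. By (B), the invariant of $\omega$ is $\bar\chi_{\mathfrak q}(a)$. Raising (7) to the power $m/\ell$ shows that this equals $u_{c',c}(\mathrm{Frob}_{\mathfrak q})=u_{c',c}(\sigma)$.

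The invariants of $\omega$ thus sum to $\eta_\sigma(c',c)$. By (B) the sum is zero. Since $c'$ was arbitrary, $c\in R$. ∎

### Step 5. Conclusion

Let $B$ be one of the simple factors of $A$, and put
$$\mathcal P=\{P\in\delta^2B(L):\delta P\in\ell B(L)\}.$$
Let $W\subset B[\ell]$ be the span of all values of the cocycles $\kappa_P$ with $P\in\mathcal P$. It is $G_K$-stable, by the cocycle identity. It is isotropic, by the Claim and (6). Hence $W\ne B[\ell]$.

By (F), some $\alpha\in\mathrm{End}_K(B)$ acts on $B[\ell]$ as a projector with kernel $W$. Thus $\alpha$ is a nonzero idempotent modulo $\ell$. For $P\in\mathcal P$ we have $\kappa_{\alpha P}=\alpha\kappa_P=0$, so $\alpha P\in\ell B(L)$.

Put $N=B(L)/\ell B(L)$. We have just shown that $\alpha$ kills $\delta^2N\cap\ker\delta$. But $\alpha$ is the identity on the $\delta$-stable subspace $\alpha\delta^2N\subset\delta^2N$. So $\delta$ is injective on that subspace. Since $\delta^m=0$ on $N$, the subspace is zero. In other words,
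$$\alpha\delta^2B(L)\subset\ell B(L).\tag{10}$$

Suppose that $\gamma$ acts nontrivially on $B(L)\otimes\mathbb Q$. Then $\gamma$ and $\alpha$ have a common eigenvector in $B(L)\otimes\bar{\mathbb Q}$, with eigenvalues $\xi\ne1$ and $\theta$ respectively. By (10), the operator $\alpha\delta^2/\ell$ preserves the lattice $B(L)/\text{torsion}$. So $\theta(\xi-1)^2/\ell$ is an algebraic integer.

Let $\mathrm{ord}$ be any valuation of $\bar{\mathbb Q}$ with $\mathrm{ord}(\ell)=1$. Since $\xi$ is a nontrivial root of unity of $\ell$-power order, $\mathrm{ord}(\xi-1)\le1/(\ell-1)$. Therefore
$$\mathrm{ord}(\theta)\ge1-\frac2{\ell-1}>0.$$
As this holds for every such valuation, the minimal polynomial of $\theta$ is congruent to $t^d$ modulo $\ell$, where $d$ is its degree.

Because $B$ is simple, $\mathbb Q[\alpha]$ is a field, so this is also the minimal polynomial of $\alpha$. Thus $\alpha$ is nilpotent modulo $\ell$, which is impossible for a nonzero idempotent. So $\gamma$ acts trivially on $B(L)\otimes\mathbb Q$ for every factor $B$. This proves Proposition 4. ∎

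## 4. Proof of Theorem 1

We use twice the fact that an orbit of an $\ell$-group with fewer than $\ell$ elements is a single point.

**Abelian varieties.** The statement passes to abelian subvarieties, so we may assume $X\ne0$. Then $X$ is $K$-isogenous to a product $A$ of $K$-simple abelian varieties. By Lemma 2 and (F), the hypotheses of Proposition 4 hold for $A$ for a set of primes $\ell$ of positive density.

Fix a finite place $v_0$ of $K$. The group $X(K_{v_0})_{\rm tors}$ is finite. Discard the finitely many $\ell$ that do not exceed its order.

Given $n$ and $\Sigma$, let $L$ be any of the infinitely many fields that Proposition 4 provides for $n$ and $\Sigma\cup\{v_0\}$. The group $\mathrm{Gal}(L/K)$ acts trivially on $X(L)\otimes\mathbb Q\cong A(L)\otimes\mathbb Q$. So the orbit of a point $P\in X(L)$ lies in $P+X(L)_{\rm tors}$. Since $L$ embeds in $K_{v_0}$ over $K$, this set has fewer than $\ell$ elements. Hence $P\in X(K)$.

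**Curves.** We follow [MR, §3]. Let $C$ be the smooth projective model of $X$, and suppose first that $C$ is geometrically irreducible. Choose a $K$-rational divisor $D$ on $C$ of degree $d>0$. The map $P\mapsto[dP-D]$ is a nonconstant $K$-morphism from $C$ to its Jacobian $\mathrm{Jac}(C)$, so its geometric fibres have bounded size.

Let $\ell$ exceed both this bound and the number of singular geometric points of $X$. Let $L/K$ be cyclic of degree $\ell^n$ with $\mathrm{Jac}(C)(L)=\mathrm{Jac}(C)(K)$. The Galois orbit of a point of $X(L)$ lies either in the singular locus or in a single fibre. It is therefore a single point, and $X(L)=X(K)$. So the theorem for $\mathrm{Jac}(C)$ implies the theorem for $X$.

If $C$ is not geometrically irreducible, its field of constants is a proper extension of $K$. For large $\ell$ we then have $C(L)=\emptyset$ for every $L/K$ of $\ell$-power degree. Only singular points remain, and the same orbit argument applies to the fields constructed for any abelian variety. ∎
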